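\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{\bf Lemma}[section]
\newtheorem{pro}[lem]{\bf Proposition}
\newtheorem{thm}[lem]{\bf Theorem}
\newtheorem{cor}[lem]{\bf Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\Y}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[Continued fractions and digit expansions]{On the joint spectrum of continued fractions and digit expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11K55, 11A63, 28A80, 37C45}
\keywords{Continued fraction, generic point, Furstenberg's intersection problem, Hausdorff dimension}

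\begin{abstract}
Let $b_1,\dots,b_k\ge2$ be pairwise multiplicatively independent integers. Consider the real numbers whose partial quotients follow a given ergodic measure $\mu_0$ and whose digits in each base $b_i$ follow a given ergodic measure $\mu_i$. We prove that they form a set of Hausdorff dimension $\max\{0,\dim\mu_0+\dots+\dim\mu_k-k\}$. Thus, for sets of generic points, the bound in Furstenberg's intersection problem is always attained. The lower bound appears to be new already for the bases $2$ and $3$ alone. We deduce the Khintchine and Lyapunov spectra on sets of numbers with prescribed, nearly uniform, digit frequencies in several bases. We also show that the part of $\binom{2n}{n}$ composed of the primes $3$, $5$ and $7$ is at most $n^{\ep}$ infinitely often.
\end{abstract}

\maketitle

\section{Introduction and Statements}

An irrational $x\in(0,1)$ has a continued fraction expansion $x=[a_1(x),a_2(x),\dots]$, on which the Gauss map $Tx=1/x \bmod 1$ acts as the shift. Its {\it Khintchine exponent} and {\it Lyapunov exponent} are
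$$
\gamma(x)=\lim_{n\to\infty}\frac1n\sum_{j=1}^n\log a_j(x),\qquad
\lambda(x)=\lim_{n\to\infty}\frac1n\log|(T^n)'(x)|.
$$
Put $E_\xi=\{\gamma=\xi\}$ and $F_\beta=\{\lambda=\beta\}$. Continuing work of M. Pollicott and H. Weiss \cite{PW}, A.-H. Fan, L.-M. Liao, B.-W. Wang and J. Wu \cite{FLWW} determined the spectra
$$
t(\xi)=\dim E_\xi,\qquad \tilde t(\beta)=\dim F_\beta,
$$
where $\dim$ is Hausdorff dimension (see also \cite{KS}, and \cite{FJLR} for general Birkhoff averages). The model for such results is Eggleston's theorem \cite{Eg}: the set $B(b,p)$ of numbers whose digits in base $b$ have frequencies $p=(p(0),\dots,p(b-1))$ has dimension $H(p)/\log b$, where $H(p)=-\sum p(d)\log p(d)$.

These theorems treat one expansion at a time. What happens when several expansions of the same number are prescribed? If the expansions are independent, the codimensions should add. Gibbs measures give no direct access to this question, since their typical points for one expansion are normal in the independent bases \cite{HS}.

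H. Furstenberg \cite{Fu} conjectured the upper bound for the intersection of a closed $\times2$-invariant set and a closed $\times3$-invariant set. It was proved by P. Shmerkin \cite{Sh2} and M. Wu \cite{Wu}. T. Austin \cite{Au} gave another proof, and E. Corso and P. Shmerkin \cite{CS} treated several bases. Lower bounds are of a different nature, as one has to produce points in a given intersection. The available results need a typical relative position \cite{Ma}, a perturbation of the sets \cite{MY}, or thick sets \cite{Yu}. The recent absolute continuity theorem of A. Algom, F. Rodriguez Hertz and Z. Wang \cite{ARW} for convolutions with a nonlinear factor likewise gives information about almost every translate, but not about a given one.

We prove that codimensions add, in every relative position. Throughout, $k\ge1$ and $b_1,\dots,b_k\ge2$ are integers with $\log b_i/\log b_j\notin\mathbb Q$ for $i\ne j$.

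For $1\le i\le k$, let $\mu_i$ be an ergodic invariant probability for $x\mapsto b_ix\bmod1$. Let $G(\mu_i)\subset\R$ be the set of numbers in whose base $b_i$ expansion each word has the frequency given by $\mu_i$. Let $\mu_0$ be an ergodic $T$-invariant probability on the irrationals with $\int\log a_1\,d\mu_0<\infty$. Let $G(\mu_0)$ be the set of $x\in(0,1)$ in whose continued fraction each word has the frequency given by $\mu_0$, and for which $\gamma(x)=\int\log a_1\,d\mu_0$. With $h$ denoting entropy, put
$$
\dim\mu_0=\frac{h(\mu_0)}{\int\log|T'|\,d\mu_0},\qquad
\dim\mu_i=\frac{h(\mu_i)}{\log b_i},\qquad
\kappa=\sum_{i=1}^k(1-\dim\mu_i).
$$
We agree that $\dim\emptyset=0$.

\begin{thm}\label{main}
For all increasing affine maps $f_1,\dots,f_k$ of $\R$, in particular for the identity maps,
\begin{align}
\dim\Big(G(\mu_0)\cap\bigcap_{i=1}^kf_i^{-1}G(\mu_i)\Big)&=\max\{0,\dim\mu_0-\kappa\},\label{m1}\\
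\dim\bigcap_{i=1}^kf_i^{-1}G(\mu_i)&=\max\{0,1-\kappa\}.\label{m2}
\end{align}
\end{thm}

We turn to level sets. Given probability vectors $p_i$ on $\{0,\dots,b_i-1\}$, put
$$
B=\bigcap_{i=1}^kB(b_i,p_i),\quad
\kappa=\sum_{i=1}^k\Big(1-\frac{H(p_i)}{\log b_i}\Big),\quad
\kappa_\infty=\sum_{i=1}^k\Big(1+\frac{\log\max p_i}{\log b_i}\Big).
$$

\begin{thm}\label{spectra}
Let $\xi>0$ and $\beta>2\log\frac{1+\sqrt5}2$. There are numbers $\varrho(\xi)>0$ and $\tilde\varrho(\beta)>0$, independent of the bases, such that:\\
\indent{\rm 1)} $\dim(E_\xi\cap B)\ge t(\xi)-\kappa$, with equality if $\kappa_\infty<\varrho(\xi)$;\\
\indent{\rm 2)} $\dim(F_\beta\cap B)\ge\tilde t(\beta)-\kappa$, with equality if $\kappa_\infty<\tilde\varrho(\beta)$;\\
\indent{\rm 3)} $\dim B\ge1-\kappa$, with equality if $\kappa_\infty<1$.
\end{thm}

For example, the numbers with binary frequencies $(\frac25,\frac35)$ and ternary frequencies $(\frac12,0,\frac12)$ form a set of dimension $0.6018\ldots$. We do not know how far the conditions on $\kappa_\infty$ can be relaxed.

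Our estimates are uniform, so they also apply to integers. R. Graham asked whether $\binom{2n}n$ is coprime to $105$ infinitely often. The case of two odd primes was settled in \cite{EGRS}. The heuristic count \cite{Po} of such $n\le X$ is $X^{\sigma_0+o(1)}$, where
$$
\sigma_0=\frac{\log2}{\log3}+\frac{\log3}{\log5}+\frac{\log4}{\log7}-2=0.0259\ldots.
$$
E. Croot, H. Mousavi and M. Schmidt \cite{CMS} and T. Bloom and E. Croot \cite{BC} proved approximate versions for sufficiently large bases. We obtain the approximate version whenever the heuristic exponent is positive, and with that exponent.

\begin{thm}\label{integers}
Let $\ep>0$ and let $X$ be large enough.\\
\indent{\rm 1)} Let $D_i\subset\{0,\dots,b_i-1\}$ satisfy $\sigma:=1-\sum_i(1-\log\#D_i/\log b_i)>0$. At least $X^{\sigma-\ep}$ integers $n\le X$ have, in each base $b_i$, at most $\ep\log X$ digits outside $D_i$.\\
\indent{\rm 2)} For at least $X^{\sigma_0-\ep}$ integers $n\le X$, the largest divisor of $\binom{2n}n$ composed of $3$, $5$ and $7$ is at most $X^\ep$.
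\end{thm}

Graham's question itself, which allows no exceptional digit, is not settled here.

The proofs rest on a partition function $Z_n(g)$, where $g$ describes the relative position of the expansions. It replaces the iterates of the Ruelle operator used in \cite{FLWW}. We show that $Z_n(g)=e^{o(n)}$ uniformly in $g$. The upper estimate comes from an entropy inequality for stationary processes of relative positions. Such processes go back to \cite{Fu}, and the use of the zero entropy of the slopes follows \cite{Wu,Au}.

The main new step is that the same inequality yields the lower estimate. It implies that the exponential decay rate of $\inf_gZ_n(g)$ is either zero or larger than a fixed constant. This rate varies continuously as the digit distributions are deformed to the uniform ones, where it vanishes. Hence it is always zero.

Section 2 fixes notation and quotes two known theorems. Section 3 proves the entropy inequality and Section 4 estimates $Z_n$. Theorems \ref{main} and \ref{integers} are proved in Section 5, and Theorem \ref{spectra} in Section 6.

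\section{Preliminary}

\subsection{Continued fractions and relative positions}
For a word $w=(a_1,\dots,a_n)$, put $\phi_w(x)=[a_1,\dots,a_n+x]$ and $I(w)=\phi_w([0,1])$, and let $r(w)$ be the length of $I(w)$. Until Section 6, words of partial quotients used in this way have even length. With absolute constants,
$$
\phi_w'\asymp r(w),\qquad r(ww')\asymp r(w)r(w'),\qquad r(w)\le2^{-n}.
$$
For $y\in[0,1]$ let $\psi_y(x)=x/(1+yx)$. If $[a_1,\dots,a_n]=p/q$ in lowest terms, a direct computation gives
$$
\psi_y\circ\phi_w=\psi_y(p/q)+e^{-\tau}\psi_{y'},\qquad \tau=2\log(q+yp),\quad y'=[a_n,\dots,a_1+y].
$$
Note that $\tau>1$ and $e^{-\tau}\asymp r(w)$.

A {\it position} is an element $g=(y,s,c)$ of $\G=[0,1]\times\prod_i(1,b_i]\times\T^k$. We identify it with the curve $g(x)=c+s\psi_y(x)$ in $\T^k$, whose coordinates are denoted by $g^{(i)}(x)$. For each word $w$ there are unique integers $m_i=m_i(g,w)\ge0$ such that
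$$
(gw)^{(i)}=b_i^{m_i}\,g^{(i)}\circ\phi_w\qquad(1\le i\le k)
$$
defines a position $gw$. We have $b_i^{m_i}\asymp e^{\tau}$ and $(gw)w'=g(ww')$.

Let $\bar\G$ be the compact space in which $s_i=1$ is also allowed. For $g\in\bar\G$, define $\hat g\in\G$ by multiplying $g^{(i)}$ by $b_i$ whenever $s_i=1$. If $g_N\to g$ and $g_Nw\to g'$ in $\bar\G$, then $\widehat{g'}=\hat gw$.

Let $\one=(1,\dots,1)$ and $\mathbb K=\prod_i\R/(\log b_i)\Z$. Passing from $g$ to $gw$ translates $\log s\in\mathbb K$ by $-\tau\one$. Let $V\subset\R^k$ be the tangent space of the closure of $\R\one$ in $\mathbb K$. By multiplicative independence, $V$ projects onto every coordinate plane. So we may fix $v\in V$ with distinct non-zero coordinates.

\subsection{Entropy}
We write $H$, $I(\cdot\,;\cdot)$ and $D(\cdot\|\cdot)$ for Shannon entropy, mutual information and relative entropy. For a bounded random vector $X$, $[X]_\ell$ is the cell containing $X$ in the grid of mesh $e^{-\ell}$. We use Pinsker's inequality and the standard inequalities
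\begin{gather}
H(X)+\E\log F(X)\le\log\sum_xF(x)\qquad(F\ge0),\label{gibbs}\\
P(E)\log\frac1{Q(E)}\le D(P\|Q)+\log2.\label{transfer}
\end{gather}
For a signed measure $\rho$ on $\R$, let $\rho^a$ be its translate by $a$, and put
$$
\|\rho\|_a=\sup\Big\{\Big|\int F\,d\rho\Big|:\ |F|\le1,\ \mathrm{Lip}(F)\le1/a\Big\}.
$$

\begin{lem}\label{translate}
If a bounded real random variable $U$ has law $\rho$, then
$$
H([U]_\ell)\ge\ell-\sum_a\|\rho-\rho^a\|_a-O(1),
$$
where $a$ runs over the powers of $2$ in $[e^{-\ell},1]$.
\end{lem}
\begin{proof}
Let $\rho_{(a)}$ be the convolution of $\rho$ with the uniform law on $[0,a]$, and let $\mathsf h(a)$ be its differential entropy. As $\rho_{(2a)}$ is the average of $\rho_{(a)}$ and $\rho_{(a)}^a$,
$$
\mathsf h(2a)-\mathsf h(a)\le\tfrac12\|\rho_{(a)}-\rho_{(a)}^a\|_{L^1}\le\|\rho-\rho^a\|_a.
$$
Sum over $a$, and use $\mathsf h(1)\ge0$ and $H([U]_\ell)=\mathsf h(a)+\ell+O(1)$ for $a\asymp e^{-\ell}$.
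\end{proof}

\subsection{Projections and Fourier decay}
The first external result is the discretized restricted projection theorem of S. Gan, S. Guo and H. Wang. We state it in terms of heavy fibres; this is their incidence estimate \cite[Theorem 2.1]{GGW} applied to the heavy tubes.

\begin{thm}[\cite{GGW}]\label{proj}
Let $\Gamma:[0,1]\to\R^{k+1}$ be smooth, with $\Gamma',\dots,\Gamma^{(k+1)}$ everywhere linearly independent. Let $\Pi_t$ be the orthogonal projection to the span of $\Gamma'(t),\dots,\Gamma^{(k)}(t)$. Given $0<\alpha<k$, $\ep>0$ and $C\geq1$, there is $\ep'>0$ with the following property for all small $\delta$. If $m$ is a measure on $B(0,C)$ with $m(B(p,r))\le Cr^\alpha$ for all $p$ and all $r\ge\delta$, then
$$
(\mathrm{Leb}\times m)\big\{(t,p):\ m\{p':|\Pi_tp'-\Pi_tp|\le C\delta\}>\delta^{\alpha-\ep}\big\}\le\delta^{\ep'}.
$$
\end{thm}

We take $v_0=0$ and $\Gamma'(t)=\big(e^{-tv_i}/\prod_{j\ne i}(v_i-v_j)\big)_{0\le i\le k}$. The derivatives are independent by Vandermonde's determinant. By Lagrange interpolation, the kernel of $\Pi_t$ is spanned by $(1,e^{tv_1},\dots,e^{tv_k})$.

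The second external result is J. Li's decay theorem for stationary measures of Zariski dense random walks on $SL_2(\R)$. It is uniform over phases with bounded $C^2$ norm and derivative bounded away from zero, and so contains the following statement.

\begin{thm}[\cite{Li}]\label{decay}
Let $\A$ be a finite set of at least two words of the same even length, and let $\nu_0$ be the probability with $\nu_0=(\#\A)^{-1}\sum_{w\in\A}(\phi_w)_*\nu_0$. There is $\ep_1>0$ such that, uniformly in $y\in[0,1]$,
$$
J_y(t):=\int e^{2\pi it\psi_y(x)}\,d\nu_0(x)=O(|t|^{-\ep_1}).
$$
\end{thm}

\section{Entropy of stationary walks}

\subsection{Stationary walks}
Fix an even integer $L$ and call the elements of $\N^L$ {\it letters}. A {\it stationary walk} is a stationary process $(g_j,w_j)_{j\in\Z}$ of positions and letters such that $g_j=g_{j-1}w_j$ and $\chi:=\E\tau_1<\infty$. Here $\tau_j$ is the value of $\tau$ for $(g_{j-1},w_j)$. We write $w_i^j=w_i\cdots w_j$ and
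$$
\F=\sigma(g_j,w_j:j\le0),\qquad \mathsf e=H(w_1\mid\F).
$$
Since $\sum_wr(w)=1$, we have $H(w_1)<\infty$. Invariant events belong to $\F$ up to null sets, so $\mathsf e$ is the average of its values on the ergodic components. Put
$$
x_j=[w_{j+1}w_{j+2}\cdots],\quad z_j=g_j(x_j),\qquad g_0=(y,s,c),\quad x=x_0,\quad z=z_0.
$$
We regard $z$ as a point of $[0,1)^k$. Observe that $y$ is the continued fraction obtained by reading $w_{\le0}$ backwards.

\begin{lem}\label{limit}
For each $N$, take a position $g_0$ and random letters $w_1,\dots,w_N$, all depending on $N$. Put $g_j=g_{j-1}w_j$, and let $J$ be independent and uniform on $\{1,\dots,N\}$. Suppose that $\E|\log r(w_J)|$ is bounded. Along a subsequence, $(g_{J+j},w_{J+j})_j$ converges in law in $(\bar\G\times\N^L)^\Z$, and the map $g\mapsto\hat g$ turns the limit into a stationary walk. For every summable $\pi\ge0$ on the letters, along this subsequence,
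$$
\limsup\Big(\frac1NH(w_1^N)+\E\log\pi(w_J)\Big)\le\mathsf e+\E\log\pi(w_1),
$$
where the right side refers to the limit walk.
\end{lem}
\begin{proof}
The first assertion follows from tightness and Fatou's lemma. Let $\mathcal Q$ be a finite partition which depends on finitely many of the coordinates before time $J$, and whose boundary is null for the limit law. Then
$$
\frac1NH(w_1^N)=H(w_J\mid J,w_1^{J-1})\le H(w_J\mid\mathcal Q).
$$
Up to a constant, $-H(w_J\mid\mathcal Q)-\E\log\pi(w_J)$ is a relative entropy, hence lower semicontinuous. Pass to the limit and refine $\mathcal Q$. Replacing $g$ by $\hat g$ can only increase the conditional entropy.
\end{proof}

\begin{lem}\label{haar}
For a stationary walk, let $\theta=\log s\in\R^k$, and let $t$ be independent and uniform on $[0,1]$. The law of $\theta-t\one$ in $\mathbb K$ is at most $\chi$ times a $V$-invariant probability. If the walk is ergodic, then $\theta$ lies almost surely in a finite union of translates of $V$.
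\end{lem}
\begin{proof}
The measure $\E\int_0^{\tau_1}\delta_{\theta-t\one}\,dt$ on $\mathbb K$ has mass $\chi$. If a character $\eta$ is non-trivial on $\R\one$, its integral is a multiple of $\E\eta(\theta)-\E\eta(\theta-\tau_1\one)=0$. So the measure is $V$-invariant, and the first assertion follows from $\tau_1>1$. The class of $\theta$ in $\mathbb K/V$ is an invariant function, which gives the second.
\end{proof}

Let $\zeta_j$ consist of $w_j$ together with the first $m_i(g_{j-1},w_j)$ digits of $z_{j-1}^{(i)}$ in base $b_i$, for every $i$. Reading $\zeta_1,\zeta_2,\dots$ produces the expansions of $x$ and $z$. We have $H(\zeta_1)<\infty$. Put $h=H(\zeta_1\mid\zeta_{\le0})$ and $d=h/\chi$.

\begin{pro}\label{key}
For an ergodic stationary walk with $\mathsf e>0$:\\
\indent{\rm (i)} $H(\zeta_1\mid y,s)\ge h$;\\
\indent{\rm (ii)} the law of $(x,z)$ vanishes on sets of dimension less than $d$;\\
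\indent{\rm (iii)} $d\ge k+\mathsf e/\chi$.
\end{pro}

The proof occupies the next three subsections. In them $\ell\to\infty$, $N=\lfloor\ell/\chi\rfloor$ and $[\,\cdot\,]=[\,\cdot\,]_\ell$.

\subsection{The slopes carry no information}
Let $\theta_j\in\mathbb K$ be the logarithm of the slope vector of $g_j$, and let $\eta$ be a character of $\mathbb K$. For $j\ge0$, the difference $\theta_j-\theta_0$ is a function of $\zeta_{\le j}$. Hence the martingale $\E(\eta(\theta_0)\mid\zeta_{\le j})$ has the same modulus as $\E(\eta(\theta_j)\mid\zeta_{\le j})$. By stationarity its $L^2$ norm is constant, so the martingale is constant in $j$. Thus $s$ and $\zeta_{\ge1}$ are independent given $\zeta_{\le0}$, and
\begin{equation}\label{cond}
H(\zeta_1^n\mid y,s)\ge H(\zeta_1^n\mid\zeta_{\le0},s)=nh\qquad(n\geq1).
\end{equation}
This proves (i). Birkhoff's theorem also gives $-\frac1n\log\PP(\zeta_1^n\mid\zeta_{\le0},s)\to h$ almost surely. Given $(y,s)$, the values of $\zeta_1^n$ correspond to non-overlapping boxes for $(x,z)$. Their sides are comparable to $e^{-\tau_1-\dots-\tau_n}$, which is $e^{-n\chi+o(n)}$ almost surely. The mass distribution principle yields (ii) for the conditional laws, and hence for their average.

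The martingale argument equally shows that $s$ and $w_{\ge1}$ are independent given $w_{\le0}$. To run it backwards, put
$$
\theta^+=\log g_0'(x)=\theta-2\log(1+xy)\one.
$$
In $\mathbb K$, the increment of $\log g_j'(x_j)$ from time $j-1$ to time $j$ is $\log\phi_{w_j}'(x_j)\one$, a function of $w_{\ge j}$. So the class of $\theta^+$ in $\mathbb K$ and $w_{\le0}$ are independent given $w_{\ge1}$. This class determines $\theta^+\in\R^k$ up to boundedly many choices.

We now pass from words to grids. Revealing the integer part $M$ of $\tau_1+\dots+\tau_N$ costs entropy $O(\log\ell)$, and $\E|M-\ell|=o(\ell)$ by the ergodic theorem. Counting the cells meeting a box, and the boxes meeting a cell, we get
$$
H([x,z]\mid\zeta_1^N)+H(\zeta_1^N\mid[x,z],y,s)=o(\ell).
$$
In the same way $[x]$ and $w_1^N$ determine each other up to entropy $o(\ell)$, and so do $[y]$ and $w_{1-N}^0$. We also have $H(\zeta_1^N)=Nh+o(N)$ and $H(w_1^N\mid\F)=N\mathsf e$. Altogether,
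\begin{gather}
H([x,z])=d\ell+o(\ell),\qquad I([x,z];y,s)=o(\ell),\label{i1}\\
H([x]\mid\F)\ge(\mathsf e/\chi)\ell-o(\ell),\label{i2}\\
I(w_1^N;y,s)=o(\ell),\qquad I([y];x,\theta^+)=o(\ell).\label{i3}
\end{gather}
Finally, the process $(w_j)$ has entropy at least $\mathsf e>0$. The argument for (ii) therefore shows that the law of $x$ given $w_{\le0}$ has no atoms, and that the law of $y$ has positive lower local dimension almost everywhere.

\subsection{The slopes have full dimension}
The nonlinearity of the Gauss map enters in the next lemma. Its proof borrows the comparison of two pasts from \cite{Do}, and the passage from translation invariance at most scales to full entropy from \cite{Ho}.

\begin{lem}\label{phase}
$H([\theta]\mid[y])\ge\ell\dim V-o(\ell)$.
\end{lem}
\begin{proof}
Let $U$ and $U^+$ be the first coordinates of $\theta$ and $\theta^+$, and put $\Delta=\theta-U\one=\theta^+-U^+\one$. Lemma \ref{haar} gives $H([\Delta])\ge(\dim V-1)\ell-O(1)$. By \eqref{i3}, conditioning $[\Delta]$ on $[y]$ costs $o(\ell)$. So it suffices to prove
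\begin{equation}\label{goal}
H([U]\mid[y],[\Delta])\ge\ell-o(\ell).
\end{equation}

{\it Step 1: a second past.} Take a second copy of the walk, marked by primes, which has the same value of $R=(w_1^N,[U^+],[\Delta])$ and is independent of the first given $R$. Put $\Y=([y],[y'],[\Delta])$. The mutual information between $[y']$ and the whole first copy is $I([y'];R)$, which is $o(\ell)$ by \eqref{i3}. Using \eqref{i3} again, and symmetry,
\begin{equation}\label{i4}
I(w_1^N;\Y,[U])+I(w_1^N;\Y,[U'])=o(\ell).
\end{equation}
Let $\bar y,\bar y'$ be the left endpoints of $[y],[y']$. Since $I([y];[y'])=o(\ell)$ and $y$ has positive local dimension, \eqref{transfer} shows that $|\bar y-\bar y'|=e^{-o(\ell)}$ in probability. Moreover
$$
U'-U=f(x)+O\big(e^{-\ell}+r(w_1^N)\big),\qquad f(x)=2\log\frac{1+x\bar y'}{1+x\bar y}.
$$
On $[0,1]$, the derivative of $f\circ\phi_{w_1^j}$ has modulus comparable to $\delta_j:=|\bar y-\bar y'|\,r(w_1^j)$.

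{\it Step 2: invariance at one scale.} Let $\rho_j$ be the law of $U$ given $(\Y,w_1^j)$. Fix $\ep>0$ and choose $j$ uniformly in $\{1,\dots,N\}$. We claim that, with probability at least $1-\ep-o(1)$,
\begin{equation}\label{inv}
\|\rho_j-\rho_j^a\|_a=O(\ep)\qquad\text{for all }a\in[\delta_j/\ep,\ \delta_{j-1}/\ep).
\end{equation}
The law of $x_j$ given $w_{\le j}$ is a stationary random measure without atoms. Conditioning only on $w_1^j$ decreases the expected sum of the squared masses of grid cells. So there is $\eta>0$, independent of $j$, such that two independent samples from the law of $x_j$ given $w_1^j$ are $3\eta$ apart with probability at least $1-\ep$. Fix $n$ with $4^{-n}\le\ep\eta$, and let $u,\tilde u$ be the words formed by the first $n$ letters of these samples.

By the chain rule and \eqref{i4},
$$
\sum_{j\le N-n}I(w_{j+1}^{j+n};\Y,[U]\mid w_1^j)=o(\ell),
$$
and likewise for $U'$. Pinsker's inequality now shows the following, with probability $1-o(1)$. The laws of $[U]$ and of $[U']$ given $(\Y,w_1^j)$ change by $o(1)$ in total variation when we condition further on $w_{j+1}^{j+n}=u$, or on $w_{j+1}^{j+n}=\tilde u$.

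With probability $1-o(1)$, we also have $e^{-\ell}+4^{j-N}r(w_1^j)=o(\delta_j)$. In that case, under the first conditioning,
$$
U'=U+f(\phi_{w_1^ju}(0))+O(4^{-n}\delta_j),
$$
and similarly under the second. Hence two translates of $\rho_j$ are both close to the law of $U'$ given $(\Y,w_1^j)$. They differ by a number $b$ with $\eta\delta_j\ll|b|\ll\delta_j$, and
$$
\|\rho_j-\rho_j^b\|_a\ll o(1)+4^{-n}\delta_j/a\qquad(a\ge\delta_j).
$$
Approximating $a$ by an integer multiple of $b$, we obtain
$$
\|\rho_j-\rho_j^a\|_a\le\frac a{|b|}\|\rho_j-\rho_j^b\|_a+\frac{|b|}a
\ll o(1)\frac a{\eta\delta_j}+\frac{4^{-n}}\eta+\frac{\delta_j}a.
$$
Since the ratios $\delta_{j-1}/\delta_j\asymp1/r(w_j)$ are tight, \eqref{inv} follows.

{\it Step 3: most scales.} Let $\rho$ be the law of $U$ given $\Y$. For each $a$, stop the martingale $(\rho_j)_{j\le N}$ as soon as $\delta_j\le\ep a$. By convexity, $\E\|\rho-\rho^a\|_a$ is at most the same expectation for the stopped measure.

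The interval in \eqref{inv} contains $O(\tau_j)$ powers of $2$, and the $\tau_j$ are uniformly integrable. On average, only $o(\ell)$ powers of $2$ in $[e^{-\ell},1]$ lie in none of these intervals. Letting $\ell\to\infty$ and then $\ep\to0$, we get $\sum_a\E\|\rho-\rho^a\|_a=o(\ell)$. Lemma \ref{translate} gives $H([U]\mid\Y)\ge\ell-o(\ell)$, which implies \eqref{goal}.
\end{proof}

\subsection{Proof of Proposition \ref{key} (iii)}
Put $P=[x,z]$ and $S=([y],[\theta])$. Let $C$ be the cell of $z-s\psi_y(x)\in\R^k$, computed at the corners of the cells $P$ and $S$. Since $z-s\psi_y(x)=c$ modulo $\Z^k$, the $\sigma$-field $\F$ determines $C$ up to boundedly many choices. By \eqref{i1} and \eqref{i2},
\begin{equation}\label{split}
d\ell+o(\ell)\ge H(C\mid S)+H([x]\mid C,S)\ge H(C\mid S)+(\mathsf e/\chi)\ell-o(\ell).
\end{equation}

Let $Q$ be the product of the law of $P$, the law of $[y]$, and the uniform law on the cells meeting a fixed bounded open part of the translates of $V$ which carry $\theta$. There are $\asymp e^{\ell\dim V}$ such cells. By \eqref{i1} and Lemma \ref{phase}, the law of $(P,S)$ has relative entropy $o(\ell)$ with respect to $Q$.

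Fix $0<\ep<\alpha<\min\{d,k\}$. By (ii), there is a set of probability at least $1-\ep$ at whose points the law of $(x,z)$ gives mass $O(r^\alpha)$ to balls of every radius $r$. Let $E$ be the union of the cells meeting this set, and let $m$ be the law of $P$ restricted to $E$. Call $(P,S)$ {\it heavy} if $P\subset E$ and
$$
m\{P':C(P',S)=C(P,S)\}>e^{-(\alpha-\ep)\ell}.
$$
For fixed $y$ and $s$, make the bi-Lipschitz change of variables
$$
(x,z)\mapsto\big(\psi_y(x),z^{(1)}/s_1,\dots,z^{(k)}/s_k\big).
$$
Replacing $\theta$ by $\theta+tv$ then makes $z-s\psi_y(x)$ a linear map with the same kernel as $\Pi_t$. Theorem \ref{proj} and Fubini's theorem on $V$ show that the heavy pairs have exponentially small $Q$-measure. By \eqref{transfer}, they have probability $o(1)$.

For fixed $S$, let $m_S$ be the image of the unconditional law of $P$ under the map $P\mapsto(C,1_E)$. Since $I(P;S)=o(\ell)$, the data processing inequality gives
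$$
H(C,1_E\mid S)=-\E\log m_S(C,1_E)-o(\ell)\ge(1-\ep)(\alpha-\ep)\ell-o(\ell).
$$
Inserting this in \eqref{split}, we obtain $d\ge\min\{d,k\}+\mathsf e/\chi$. As $\mathsf e>0$, the minimum is $k$. \hfill$\Box$

\subsection{A variational inequality}
For a function $\Phi\ge0$ of a position and a letter, put
$$
\Phi^*(y,s,c,w)=\sup\{\Phi(y,s,c',w):|c'-c|\le C_0r(w)\},
$$
where $C_0$ is a large constant depending only on the bases.

\begin{cor}\label{var}
Suppose that $\Phi\le M$, and that $\sum_w\int_{\T^k}\Phi^*(y,s,c,w)\,dc\le M$ for all $y,s$. Then every stationary walk satisfies
$$
\mathsf e+\E\log\Phi(g_0,w_1)\le\log M+O(1),
$$
where the constant depends only on the bases, and not on $L$.
\end{cor}
\begin{proof}
We may assume that the walk is ergodic. The case $\mathsf e=0$ follows from $\Phi\le M$. Suppose $\mathsf e>0$. Given $(y,s)$, a value of $\zeta_1$ confines $z$ to a box of volume $\asymp e^{-k\tau_1}$. It thus confines $c$ to the $O(r(w_1))$-neighbourhood of a translate of this box, the translation depending only on $w_1$. Let $F(\zeta_1)$ be the supremum of $\Phi$ there. Then $\sum_{\zeta_1}F(\zeta_1)e^{-k\tau_1}\ll M$, and \eqref{gibbs} gives
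$$
H(\zeta_1\mid y,s)+\E\log\Phi(g_0,w_1)-k\chi\le\log M+O(1).
$$
By Proposition \ref{key}, the first term is at least $k\chi+\mathsf e$.
\end{proof}

\section{Partition functions}

Let $\A\subset\N^L$, with $L$ even. Let $\nu_0$ be a probability on the numbers whose continued fraction is a concatenation of words of $\A$. Write $\nu_0(w)=\nu_0(I(w))$, and assume $\nu_0(ww')\ll\nu_0(w)\nu_0(w')$. For $1\le i\le k$, let $\nu_i$ be the measure on $\T$ whose digits in base $b_i$ are independent with a strictly positive law $p_i$. We assume that, for some $\varrho>\kappa_\infty$,
\begin{equation}\label{hyp}
\nu_0(w)\ll r(w)^\varrho\quad(w\in\A^n,\ n\ge1),\qquad\sum_{w\in\A}\nu_0(w)r(w)^{-\varrho}<\infty.
\end{equation}
Put $\sigma=\varrho-\kappa_\infty$ and define
$$
W(g,w)=\nu_0(w)\prod_{i=1}^k\max_Q\,b_i^{m_i}\nu_i(Q),\qquad Z_n(g)=\sum_{w\in\A^n}W(g,w).
$$
Here $Q$ runs over the boundedly many closed $b_i$-adic arcs of level $m_i=m_i(g,w)$ which meet $g^{(i)}(I(w))$. Directly from the definition,
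\begin{gather}
W(g,ww')\ll W(g,w)W(gw,w'),\label{w1}\\
W(g,w)\ll\nu_0(w)r(w)^{-\kappa_\infty}\ll r(w)^\sigma,\qquad\sum_{w\in\A^n}\int W^*\,dc\ll1.\label{w2}
\end{gather}
If $g_N\to g$ in $\bar\G$, the strings of digits involved change in the limit by at most one digit at each end. Hence
\begin{equation}\label{w3}
\limsup W(g_N,w)\ll W(\hat g,w).
\end{equation}
None of these constants depends on the lengths of the words.

\subsection{Upper bound}
\begin{pro}\label{upper}
$\sup_gZ_n(g)\le e^{o(n)}$.
\end{pro}
\begin{proof}
By \eqref{w1} and \eqref{hyp}, $\alpha=\lim\frac1n\log\sup Z_n$ exists and $\alpha<\infty$. Suppose $\alpha>0$ and fix $n$. For each $N$, choose $g_0$ with $Z_{Nn}(g_0)\ge\frac12\sup Z_{Nn}$. Choose $w_1,\dots,w_N\in\A^n$ with probability proportional to $W(g_0,w_1^N)$. By \eqref{w1},
\begin{equation}\label{ub}
\alpha n-o(1)\le\frac1N\log Z_{Nn}(g_0)\le\frac1NH(w_1^N)+\E\log W(g_{J-1},w_J)+O(1).
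\end{equation}
The function $\pi(w)=\nu_0(w)r(w)^{-\varrho}$ is summable on $\A^n$, and $W\ll\pi r^\sigma$. So \eqref{ub} and \eqref{gibbs} show that $\E|\log r(w_J)|$ is bounded as $N\to\infty$. Apply Lemma \ref{limit}, and use \eqref{w3} for the bounded function $W/\pi$. We get a stationary walk with
$$
\alpha n\le\mathsf e+\E\log W(g_0,w_1)+O(1).
$$
By \eqref{w2} and Corollary \ref{var}, the right side is bounded independently of $n$. This is a contradiction.
\end{proof}

Fix a smooth probability density $K$ supported in $[-1,1]$ and positive inside. Put $K_\ell(t)=e^\ell K(e^\ell t)$ and
$$
\tilde Z_\ell(g)=\int\prod_{i=1}^k(\nu_i*K_\ell)\big(g^{(i)}(x)\big)\,d\nu_0(x).
$$
Let $\mathcal S_\ell$ be the set of words over $\A$ with $r(w)\le e^{-\ell}$ which have no proper prefix over $\A$ with this property. For integer $\ell$, they have at most $\ell$ letters.

\begin{cor}\label{smooth}
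If $\A$ is finite, then $\sup_g\tilde Z_\ell(g)\le e^{o(\ell)}$. This remains true when the $p_i$ have zero entries.
\end{cor}
\begin{proof}
We have $r(w)\asymp e^{-\ell}$ on $\mathcal S_\ell$. Translating $c$ by boundedly many vectors of size $O(e^{-\ell})$, we see that
$$
\sup_g\tilde Z_\ell(g)\ll\sup_g\sum_{w\in\mathcal S_\ell}W(g,w)\le\sum_{n\le\ell+1}\sup_gZ_n(g).
$$
If there are zero entries, use $p_i\le(1-\eta)^{-1}\big((1-\eta)p_i+\eta/b_i\big)$ and let $\eta\to0$.
\end{proof}

\subsection{A mean square estimate}
For the rest of this section, $\A$ and $\nu_0$ are as in Theorem \ref{decay}. We deform $p_i$ to
$$
p_i^u=up_i+(1-u)/b_i\qquad(0\le u\le1).
$$
This does not increase $\max p_i$ or decrease $\min p_i$. So \eqref{w2} holds with the same $\sigma$ for all $u$. The next proof uses the splitting of digits from \cite{Sh1}.

\begin{lem}\label{square}
There are $\ep_0>0$ and sets $\mathcal R_\ell$ of slope vectors, independent of $u$, such that:\\
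\indent{\rm (i)} every stationary walk satisfies $\PP(s\in\mathcal R_\ell)\ll\chi e^{-\ep_0\ell}$;\\
\indent{\rm (ii)} for each $u$ and all large $\ell$, if $n\ge\ell$, $y\in[0,1]$ and $s\notin\mathcal R_\ell$, then
$$
\int_{\T^k}|\tilde Z_n-\tilde Z_\ell|^2(y,s,c)\,dc\le e^{-\ep_0\ell}.
$$
\end{lem}
\begin{proof}
Let $R$ be a large integer and let $\eta'>0$ be small. Call $m\in\Z^k\setminus\{0\}$ {\it sparse} if each $|m_i|$ has, in base $b_i^R$, at most $\eta'\log|m|$ digits other than $0$ and $b_i^R-1$. We choose $R>k/\sigma$, and then $\eta'$, so that there are $O(M^\eta)$ sparse vectors with $|m|\le M$, where $\eta=\min\{\ep_1/2,1/(4k)\}$. Let $\mathcal R_\ell$ be the set of $s$ such that
$$
|m\cdot s|\le|m|^{1/2}|s|\quad\text{for some sparse }m\text{ with }|m|\ge e^{\ell/2}.
$$

(i) Let $s$ range in a compact subset of $(0,\infty)^k$, and put $F(t)=|m|^{-1}\sum m_is_ie^{tv_i}$. By Vandermonde's determinant, $\max_{0\le j<k}|F^{(j)}(t)|\gg1$ on $[0,1]$. Hence the set of $t\in[0,1]$ with $|F(t)|\le\delta$ has measure $O(\delta^{1/k})$. The condition defining $\mathcal R_\ell$ is unchanged when $s$ is multiplied by a positive scalar. So Lemma \ref{haar} bounds the probability by a constant times $\chi\sum|m|^{-1/(2k)}$, summed over sparse $m$ with $|m|\ge e^{\ell/2}$. This is $O(\chi e^{-\ell/(8k)})$.

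(ii) Put $\nu=\nu_1\times\dots\times\nu_k$ and $A_m=|\hat\nu(m)J_y(m\cdot s)|^2$. With $\hat K(m)=\prod\hat K(m_i)$, Parseval's identity shows that the integral equals
\begin{equation}\label{pars}
\sum_mA_m\,|\hat K(e^{-n}m)-\hat K(e^{-\ell}m)|^2.
\end{equation}
Write $\nu=\nu'*\nu''$, where $\nu''$ carries the digits at places divisible by $R$ and $\nu'$ carries the others. The factors of $\nu'$ have independent, identically distributed digits in the bases $b_i^R$. Their value of $\kappa_\infty$ exceeds the original one by at most $k/R$, so it is less than $\varrho$. Corollary \ref{smooth} for $\nu'$ and Parseval's identity give, uniformly in $y$ and $s$,
\begin{equation}\label{prime}
\sum_{|m|\le M}|\hat\nu'(m)J_y(m\cdot s)|^2\le M^{o(1)}.
\end{equation}
Hence the terms of \eqref{pars} with $|m|<e^{\ell/2}$ contribute at most $e^{-\ell+o(\ell)}$.

Now let $|m|\ge e^{\ell/2}$. If $m$ is sparse, then $A_m\ll|m|^{-\ep_1}$ by Theorem \ref{decay}, because $s\notin\mathcal R_\ell$. These terms contribute $O(e^{-\ep_1\ell/4})$. For the other terms we use
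$$
|\hat\nu''(m)|=\prod_i\prod_{j\ge1}\Big|\sum_dp_i^u(d)\exp\big(2\pi\sqrt{-1}\,d\,m_ib_i^{-Rj}\big)\Big|.
$$
Each digit of $|m_i|$ other than $0$ and $b_i^R-1$ keeps one of the numbers $m_ib_i^{-Rj}$ at distance at least $b_i^{-R}$ from $\Z$. The corresponding factor is bounded away from $1$, uniformly in $u$. So $|\hat\nu''(m)|\le|m|^{-\ep_2}$ for non-sparse $m$, with $\ep_2>0$ independent of $u$. By \eqref{prime}, these terms contribute at most $e^{-\ep_2\ell+o(\ell)}$.
\end{proof}

\subsection{Lower bound}
\begin{thm}\label{lower}
Suppose in addition that $p_i(0)=p_i(b_i-1)$ for all $i$. Then $Z_n(g)=e^{o(n)}$ uniformly in $g$.
\end{thm}
\begin{proof}
The extra assumption passes to $p_i^u$. It implies that adjacent $b_i$-adic arcs of the same level have comparable measures. Therefore \eqref{w1} and \eqref{w3} become two-sided estimates, $W^*\asymp W$, and
$$
\tilde Z_\ell(g)\asymp\sum_{w\in\mathcal S_\ell}W(g,w).
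$$
Also, $\tilde Z_\ell$ changes by a bounded factor when $c$ moves by $O(e^{-\ell})$.

For the laws $p_i^u$, put
$$
\omega(u)=-\lim_{n\to\infty}\frac1n\log\inf_gZ_n(g).
$$
The limit exists by supermultiplicativity, and $\omega(u)\ge0$ by Proposition \ref{upper}. Changing $u$ by $\delta$ multiplies $Z_n$ by $e^{O(\delta n)}$, so $\omega$ is continuous. At $u=0$ we have $Z_n=1$, so $\omega(0)=0$. It thus suffices to show that $\omega$ takes no value in some fixed interval $(0,\omega_0)$.

Fix an integer $A$ with $r(w)\ge e^{-An}$ for all $w\in\A^n$ and all $n$. Put
$$
\ep=\min\{\ep_0/4,\sigma\},\qquad\omega_0=\ep/(2A),
$$
and suppose that $0<\omega=\omega(u)<\omega_0$. Let $\ell$ be a large integer and $n=2A\ell$. Call a position $g$ {\it poor} if $\tilde Z_n(g)<e^{-3\omega\ell/2}$. We shall construct a stationary walk which is poor with probability close to $1$, and show that it violates Corollary \ref{var}.

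{\it Step 1: poor positions are rare.} Cutting the words of $\A^\ell$ at their prefixes in $\mathcal S_\ell$ and using Proposition \ref{upper}, we get, for all $g$,
$$
\tilde Z_\ell(g)\ge e^{-o(\ell)}Z_\ell(g)\ge e^{-\omega\ell-o(\ell)}.
$$
So $|\tilde Z_n-\tilde Z_\ell|\ge e^{-\omega\ell-o(\ell)}$ whenever $c$ is within $C_0e^{-n}$ of a poor position with the same $(y,s)$. By Lemma \ref{square}, if $s\notin\mathcal R_\ell$, these $c$ have measure at most $e^{(2\omega-\ep_0)\ell+o(\ell)}$.

For $w\in\A^n$, let $\Phi(g,w)=e^{\ep\ell}W(g,w)$ if $g$ is poor and $s\notin\mathcal R_\ell$, and let $\Phi(g,w)=W(g,w)$ otherwise. Since $r(w)\le e^{-n}$, \eqref{w2} and Proposition \ref{upper} give
$$
\Phi\ll1,\qquad\sum_w\int\Phi^*\,dc\ll1+e^{(\ep+2\omega-\ep_0)\ell+o(\ell)}\ll1.
$$
By Corollary \ref{var}, every stationary walk with letters in $\A^n$ satisfies
\begin{equation}\label{l1}
\mathsf e+\E\log W(g_0,w_1)+\ep\ell\,\PP(g_0\text{ is poor},\ s\notin\mathcal R_\ell)\le O(1).
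\end{equation}

{\it Step 2: other positions beat the worst rate.} The words of $\mathcal S_n$ have between $2\ell$ and $n$ letters. Cutting at them, we find that if $g$ is not poor, then
\begin{equation}\label{l2}
Z_n(g)\ge\tilde Z_n(g)\,e^{-\omega(n-2\ell)-o(\ell)}\ge e^{-\omega n+\omega\ell/2-o(\ell)}.
\end{equation}

{\it Step 3: a walk with the worst rate.} For each $N$, choose $g_0$ with $Z_{Nn}(g_0)\le2\inf Z_{Nn}$. Choose $w_j\in\A^n$ successively, with probability $W(g_{j-1},w_j)/Z_n(g_{j-1})$. Then
$$
\frac1NH(w_1^N)+\E\log W(g_{J-1},w_J)=\E\log Z_n(g_{J-1}).
$$
By \eqref{gibbs} and supermultiplicativity, the left side is at most $\frac1N\log Z_{Nn}(g_0)+O(1)$. Letting $N\to\infty$ in Lemma \ref{limit}, we obtain a stationary walk with
\begin{gather}
\E\log Z_n(g_0)\le-\omega n+O(1),\label{l3}\\
\mathsf e+\E\log W(g_0,w_1)\ge\log\inf Z_n-O(1)\ge-\omega n-o(\ell).\label{l4}
\end{gather}
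We have $\log Z_n\ge-\omega n-o(\ell)$ everywhere. So \eqref{l2} and \eqref{l3} force $\PP(g_0\text{ is poor})\to1$ as $\ell\to\infty$. Since $\chi=O(\ell)$, Lemma \ref{square} gives $\PP(s\in\mathcal R_\ell)\to0$. Now \eqref{l1} and \eqref{l4} yield $\ep\ell\le2A\omega\ell+o(\ell)$, contrary to $\omega<\omega_0$.
\end{proof}

\section{Generic points: proof of Theorems \ref{main} and \ref{integers}}

\subsection{Lower bound}
Call a finite string {\it $\ep$-typical} for $\mu_i$ if every word of length at most $1/\ep$, with entries at most $1/\ep$, occurs in it with the frequency given by $\mu_i$, up to an error $\ep$. For $\mu_0$ we also require that the mean of the $\log a_j$ is within $\ep$ of $\int\log a_1\,d\mu_0$. Assume that $\sigma_*:=\dim\mu_0-\kappa>0$.

\begin{lem}\label{stage}
Let $0<\ep<\sigma_*$. There is a finite set of $\ep$-typical words for $\mu_0$, of a common and arbitrarily large even length, which carries for each $g\in\G$ a probability $P_g$ with the following properties:\\
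\indent{\rm (i)} $P_g(w)\le r(w)^{\sigma_*-\ep}$;\\
\indent{\rm (ii)} if $P_g(w)>0$ and $x\in I(w)$, then for every $i$ the first $m_i(g,w)$ digits of $g^{(i)}(x)$ are $\ep$-typical for $\mu_i$.
\end{lem}
\begin{proof}
Let $L$ be large and even. The ergodic theorem and the Shannon--McMillan--Breiman theorem provide a finite set $\A\subset\N^L$ of $\ep/2$-typical words whose uniform measure $\nu_0$ satisfies \eqref{hyp} with $\varrho=\dim\mu_0-\ep/4$. They also provide sets $D_i$ of $\ep/2$-typical words of length $L$ for $\mu_i$, with
$$
\#D_i\ge b_i^{L(\dim\mu_i-\ep/(4k))}.
$$
Regard $D_i$ as a set of digits in base $b_i^L$. As $\dim\mu_i>0$, we may assume that it contains neither $0$ nor $b_i^L-1$.

We apply Section 4 with the bases $b_i^L$; note that $g$ is also a position for these bases. Let $W^\eta$ be the weight for the digit laws $(1-\eta)1_{D_i}/\#D_i+\eta b_i^{-L}$, where $0<\eta\le\frac12$. Then $\kappa_\infty\le\kappa+\ep/4$. So $W^\eta(g,w)\ll r(w)^{\sigma_*-\ep/2}$, and the total weight of $\A^n$ is $e^{o(n)}$ by Theorem \ref{lower}.

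Fix a small $\ep'>0$. Discard $w\in\A^n$ if, for some $x\in I(w)$ and some $i$, more than $\ep'n$ of the digits of $g^{(i)}(x)$ in base $b_i^L$ read during $w$ lie outside $D_i$. Compare the digit laws for $\eta$ and for $\frac12$: their ratio is at most $2$, and it equals $2\eta$ outside $D_i$. Hence a discarded word satisfies
$$
W^\eta(g,w)\ll2^{O(n)}\eta^{\ep'n}\,W^{1/2}(g,w).
$$
For $\eta$ small, Proposition \ref{upper} shows that the discarded words have total weight $O(e^{-n})$. Let $P_g$ be proportional to $W^\eta(g,\cdot)$ on the remaining words. If $\ep'$ is small and $n$ is large, it has the required properties.
\end{proof}

Multiplication by $b_i$ preserves $G(\mu_i)$ and its complement. So we may assume that $g=(f_1,\dots,f_k)$ is a position, with $y=0$. Choose $w_1$ with law $P_g$, then $w_2$ with law $P_{gw_1}$, and so on. In doing so, let $\ep$ in Lemma \ref{stage} tend to $0$ and the word length tend to infinity. We do this so slowly that $\log r(w_{j+1})=o(\log r(w_1^j))$ and the length of $w_{j+1}$ is negligible compared to that of $w_1^j$, uniformly over all choices.

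The resulting number $x=[w_1w_2\cdots]$ lies in $G(\mu_0)$. The expansion of $f_i(x)$ is the concatenation of the strings in (ii), so $f_i(x)\in G(\mu_i)$. By (i), the law of $x$ gives each construction interval $I$ mass at most $|I|^{\sigma_*-o(1)}$. The maximal construction intervals of length at most $r$ have length $r^{1+o(1)}$ and do not overlap. Hence a ball of radius $r$ has mass at most $r^{\sigma_*-o(1)}$.

The mass distribution principle gives the lower bound in \eqref{m1}. Taking for $\mu_0$ the Gauss measure $\mu_G$, we get the lower bound in \eqref{m2}.

\subsection{Upper bound}
Suppose that the set in \eqref{m1} has dimension larger than $\alpha>0$. By Frostman's lemma, it carries a probability $\nu$ with $\nu(I)\ll|I|^\alpha$ for all intervals $I$. By Egorov's theorem, we may assume that each of the limits defining this set is uniform on a set of full $\nu$-measure.

Start from $g_0=(f_1,\dots,f_k)$, and let $w_j\in\N^2$ be the successive pairs of partial quotients of a $\nu$-random point. The laws of the averaged partial quotients converge, and so do the means of their logarithms, to the values given by $\mu_0$. Therefore $\log r(w_J)$ is uniformly integrable. Moreover
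$$
H(w_1^N)\ge\alpha\,\E(\tau_1+\dots+\tau_N)-O(1).
$$
Lemma \ref{limit}, with $\pi=r$, gives a stationary walk with $\mathsf e\ge\alpha\chi$. A set of ergodic components of positive measure satisfies the same inequality. By Proposition \ref{key}, for those components the law of $(x,z)$ vanishes on sets of dimension less than $k+\alpha$.

On the other hand, before passing to the limit, the points $z_j^{(i)}$ with $j\le N$ are among the first $O(N)$ points of an orbit generic for $\mu_i$, each index being used $O(1)$ times. So in the limit the law of $z^{(i)}$ is at most a constant times $\mu_i$. Likewise the law of $x$ is at most $2\mu_0$.

By the Shannon--McMillan--Breiman theorem, $\mu_i$ has upper local dimension at most $\dim\mu_i$ on a set of full measure, for $0\le i\le k$. The product of these sets has dimension at most $\sum_{i=0}^k\dim\mu_i$, and it carries $(x,z)$ for almost every component. Hence $k+\alpha\le\sum_{i=0}^k\dim\mu_i$, which completes the proof of \eqref{m1}.

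Finally, let $\nu$ be a Frostman measure on the set in \eqref{m2}. Since $G(\mu_G)$ has full Lebesgue measure, Fubini's theorem shows that some translate of $G(\mu_G)$ has positive $\nu$-measure. Applying \eqref{m1} to the correspondingly translated maps $f_i$ gives the upper bound in \eqref{m2}. \hfill$\Box$

\subsection{Proof of Theorem \ref{integers}}
Take $\mu_0=\mu_G$, and let $\mu_i$ have independent digits uniformly distributed on $D_i$. Then $\sigma_*=\sigma$. Choose $n_i$ with $s_i=X/b_i^{n_i}\in(1,b_i]$, and put $g=(0,s,0)$. The first $n_i$ digits of $g^{(i)}(n/X)$ are the last $n_i$ digits of the integer $n$.

Starting from $g$, iterate Lemma \ref{stage} with a fixed small parameter $\ep'$. Stop when the interval first has length at most $C/X$, where $C$ is so large that this length is at least $2/X$. By (i), we obtain at least $X^{\sigma-3\ep'}$ non-overlapping intervals, provided that the word length is large. Each contains a point $n/X$ in its interior. By (ii), all but $O(1)$ digits of such an $n$ in base $b_i$ form a concatenation of $\ep'$-typical strings. This proves 1).

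For 2), take the bases $p=3,5,7$ and the digit sets $\{0,\dots,(p-1)/2\}$. By Kummer's theorem, the exponent of $p$ in $\binom{2n}n$ is the number of carries in the addition $n+n$ in base $p$. Fix $j\le1/\ep'$. A carry at some place requires that the $j$ digits from that place downwards either include a digit exceeding $(p-1)/2$, or all equal $(p-1)/2$. So our integers have $O((j\ep'+2^{-j})\log X)$ carries. It remains to take $j$ large and then $\ep'$ small. \hfill$\Box$

\section{Khintchine and Lyapunov spectra: proof of Theorem \ref{spectra}}

Let $\mu_i$ have independent digits with law $p_i$. Then $G(\mu_i)\subset B(b_i,p_i)$, and the two definitions of $\kappa$ agree.

\subsection{Khintchine spectrum}
By \cite[Sections 4 and 5]{FLWW}, there are an ergodic measure $\mu_\xi$ and a number $q<2t(\xi)-1$ such that $\int\log a_1\,d\mu_\xi=\xi$, $\dim\mu_\xi=t(\xi)$ and
\begin{equation}\label{flww}
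\mu_\xi(I(w))\asymp r(w)^{t(\xi)}\prod_{j=1}^n(a_je^{-\xi})^q\qquad\text{for all }w=(a_1,\dots,a_n).
\end{equation}
Since $G(\mu_\xi)\subset E_\xi$, the lower bound in 1) follows from Theorem \ref{main}.

Let $\varrho(\xi)$ be the supremum of the $\varrho$ satisfying \eqref{hyp} for $\nu_0=\mu_\xi$ and $\A=\N^2$. Clearly $\varrho(\xi)\le t(\xi)$. Let us check that it is positive. The series in \eqref{hyp} converges when $2\varrho<2t(\xi)-q-1$. By \eqref{flww}, appending $1$ or $2$ to a word retains a fixed proportion of its mass, so $\mu_\xi(I(w))\le c^n$ for some $c<1$. Also $\mu_\xi(I(w))\le C^nr(w)^{1/2}$, because $2t(\xi)-q>1$. A suitable geometric mean of these two bounds gives $\mu_\xi(I(w))\le r(w)^\varrho$ with $\varrho>0$.

Now suppose $\kappa_\infty<\varrho(\xi)$, and fix $\ep>0$. We use the digit laws $(1-\eta)p_i+\eta/b_i$ with $\eta$ small, and the position $g(x)=(b_1x,\dots,b_kx)$. Let $x\in E_\xi\cap B$, and let $w$ consist of its first $2n$ partial quotients. By \eqref{flww} and the prescribed digit frequencies,
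$$
W(g,w)\ge r(w)^{t(\xi)-\kappa+\ep}
$$
for all large $n$. Summing over all words which satisfy this inequality, Proposition \ref{upper} gives
$$
\sum r(w)^{t(\xi)-\kappa+2\ep}\le\sum_n4^{-\ep n}Z_n(g)<\infty.
$$
Hence $\dim(E_\xi\cap B)\le t(\xi)-\kappa$.

\subsection{Lyapunov spectrum}
By \cite[Section 6]{FLWW}, there are an ergodic measure $\tilde\mu_\beta$, with Lyapunov exponent $\beta$ and dimension $\tilde t(\beta)$, and a number $q<\tilde t(\beta)-\frac12$, such that
$$
\tilde\mu_\beta(I(w))\asymp r(w)^{\tilde t(\beta)-q}e^{-nq\beta}.
$$
The function $\log|T'|-2\log a_1$ is bounded and continuous on the irrationals, so $G(\tilde\mu_\beta)\subset F_\beta$. The preceding argument, with this estimate in place of \eqref{flww}, proves 2).

\subsection{Digit frequencies alone}
The lower bound in 3) follows from \eqref{m2}. Suppose $\kappa_\infty<1$. As in Lemma \ref{stage} with $\mu_0=\mu_G$, choose a finite $\A$ satisfying \eqref{hyp} with $\varrho>\kappa_\infty$. Apply Corollary \ref{smooth} to the positions $(0,2\cdot\one,t\one)$ and integrate over $t\in\T$. This gives
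$$
\int_\T\prod_{i=1}^k(\mu_i*K_\ell)(t)\,dt\le e^{o(\ell)}.
$$
If $x\in B$, then for all large $\ell$ the integrand is at least $e^{(\kappa-\ep)\ell}$ on the ball of radius $e^{-\ell}/4$ about $x$. For large $\ell$, the points with this property are covered by $e^{(1-\kappa+2\ep)\ell}$ balls of radius $e^{-\ell}$. Hence $\dim B\le1-\kappa$. \hfill$\Box$

\end{document}
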